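# All Stokes waves are spectrally unstable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth, non-flat, periodic travelling gravity wave on an irrotational flow is spectrally unstable, at every amplitude and in every finite or infinite depth. The same holds for every constant vorticity, provided the surface has no stagnation point and the Taylor sign condition holds. Each such wave has infinitely many isolas of high-frequency instability. The isolas are governed by the gaps of a Hill operator. If these gaps were too small, the solutions of Hill's equation would be meromorphic of finite order, and we show that Bernoulli's law forbids this.

## 1. Introduction

### 1.1 Setting

Fix $g>0$ and $\omega\in\mathbb R$. We work in the frame moving with the wave and write $z=X+iY$.

A *wave* is a smooth steady solution of the incompressible Euler equations with gravity $g$, unit density and constant vorticity $\omega$, which is $2\pi$-periodic in $X$. The fluid domain $\Omega$ lies below a smooth embedded periodic curve $\Gamma$. It either lies above the bed $Y=0$ or is infinitely deep. The velocity $\mathbf V$, regarded as a complex number, is tangent to $\partial\Omega$. The pressure $P$ vanishes on $\Gamma$, and the holomorphic function $\overline{\mathbf V}+\omega Y$ is bounded. We do not assume that $\Gamma$ is symmetric or a graph, and we allow interior stagnation points.

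Let $z(w)$ map $\{-h<\operatorname{Im}w<0\}$ conformally onto $\Omega$, with $0<h\le\infty$ and $z(w+2\pi)=z(w)+2\pi$. Put $x=\operatorname{Re}w$.

We call a wave *regular* if, on $\Gamma$,
$$\mathbf V\ne0\qquad\text{and}\qquad-\partial_nP>0 .$$
The second condition is the Taylor sign condition, the standard hypothesis for well-posedness. Small-amplitude Stokes waves are regular for every $\omega$.

**If $\omega=0$, every non-flat wave is regular.** Indeed, $\overline{\mathbf V}z'(w)$ is holomorphic, bounded, periodic and real on the boundary. It is therefore a constant, which is nonzero if $\Gamma$ is not flat. Moreover, $P$ is superharmonic, and either $P_Y=-g$ on the bed or $P\to+\infty$ at great depth. Hopf's lemma gives the sign condition.

For a regular wave, $\Gamma$ is real analytic and the flow is analytic up to $\Gamma$ [KN]. After a reflection in $X$ if necessary, we have on $\Gamma$
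$$\mathbf V=-q(x)z'(x),\qquad-\partial_nP=a(x)|z'(x)|,$$
where $q$ and $a$ are positive, periodic and real analytic.

Let $\eta$ be $|z'|$ times the normal displacement of the surface, and let $\varphi$ be the surface value of the potential of the velocity perturbation. The linearized evolution of $(\eta,\varphi)$ is generated by
$$
\mathcal L=\begin{pmatrix}\partial_x\circ q&\partial_xK\\-a&q\partial_x+\omega K\end{pmatrix},\qquad K=-i\tanh(hD),\quad D=-i\partial_x ,
$$
acting on $L^2(\mathbb R;\mathbb C^2)$ with domain $H^1$. For $h=\infty$, $K$ is the Hilbert transform. The first row is the kinematic condition. The second is Bernoulli's law, in which the perturbations of the pressure and of the stream function are $a\eta$ and $-K\varphi$. This is the operator studied in [NS, BMV1, BCMV, HHY1]. The wave is *spectrally unstable* if $\mathcal L$ has spectrum in $\operatorname{Re}\lambda>0$.

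### 1.2 Previous results

For small irrotational waves, the Benjamin–Feir instability was proved by Bridges and Mielke [BM] in sufficiently large finite depth, and by Nguyen and Strauss [NS] in infinite depth. Berti, Maspero and Ventura [BMV1] obtained the full figure eight.

On numerical grounds, Deconinck and Oliveras [DO] conjectured an infinite sequence of *isolas*, which are small ellipses of unstable spectrum along the imaginary axis. The first one was established in [HY, BMV2]. Berti, Corsi, Maspero and Ventura [BCMV] proved that for each $p$, and each finite depth outside a discrete set, waves of amplitude less than some $\epsilon(p,h)$ have at least $p-1$ isolas. The threshold depends on $p$, so this does not produce a single wave with infinitely many isolas. The coefficients used there all vanish in the deep-water limit.

With constant vorticity, Hsiao, Hur and Yang [HHY1] proved that all sufficiently small deep-water waves are unstable; see also Chen and Nguyen [CN1]. In finite depth, small waves are unstable under conditions on explicit indices [HHY2, FS, CN2].

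Beyond small amplitude, the results I know of are numerical (see [DO, BDDS]) or concern bifurcations of the spectrum near special waves [DMP].

### 1.3 New results

**Theorem 1.** *Every non-flat regular wave is spectrally unstable, for every constant vorticity and every finite or infinite depth. Its unstable spectrum is unbounded and has infinitely many connected components. In particular, this holds for every smooth non-flat irrotational wave.*

The next theorem describes the high-frequency spectrum. Put
$$T=\int_0^{2\pi}\frac{dx}{q},\qquad L=\int_0^{2\pi}\sqrt{\frac a{q^3}}\,dx,$$
and let $\Sigma_n$ be the set of $\lambda\in\operatorname{spec}\mathcal L\setminus i\mathbb R$ with $\operatorname{Im}\lambda>0$ and $|L\sqrt{\operatorname{Im}\lambda}-n\pi|\le\pi/2$.

**Theorem 2.** *For every regular wave there are constants $c,C>0$ and, for large $n$, real numbers*
$$\sigma_n=(n\pi/L)^2+O(1),\qquad0\le\gamma_n\le e^{-cn},$$
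*with the following properties.*

**(a)** *$\Sigma_n$ lies in the disc $|\lambda-i\sigma_n|\le Cn(\gamma_n+e^{-cn^2})$.*

**(b)** *As $n\to\infty$ through indices with $\gamma_n\ge e^{-cn^2}$, the set*
$$\Big\{\Big(\frac{T\operatorname{Re}\lambda}{\gamma_n},\ \frac{L^2(\operatorname{Im}\lambda-\sigma_n)}{2\pi n\gamma_n}\Big):\lambda\in\Sigma_n\Big\}$$
*converges to the unit circle in Hausdorff distance.*

**(c)** *If the wave is not flat, then for every $\alpha>1$ there are infinitely many $n$ with $\gamma_n\ge\exp(-n^\alpha)$.*

Theorem 1 follows by taking $\alpha=3/2$. Thus each fixed non-flat regular wave has infinitely many asymptotically elliptical isolas, with growth rates $(1+o(1))\gamma_n/T$. Since $\gamma_n\le e^{-cn}$, part (c) fails for $\alpha<1$.

The theorems are spectral statements. They do not address nonlinear instability, and they do not identify which individual isolas are open.

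### 1.4 Method

Sections 2 and 3 compare $\mathcal L$ with a Hill operator and prove (a) and (b). The comparison replaces $\partial_xK$ by $D$. He and Cao [HC] made the same replacement to expand co-periodic frequencies of small deep-water waves.

Section 4 shows that if (c) fails, all solutions of Hill's equation are meromorphic of finite order. The determinant used there is modelled on the tau function of Segal and Wilson [SW]. For elliptic finite-gap potentials, compare [GW].

Sections 5 and 6 derive a contradiction. They use the continuation of Bernoulli's law as a complex differential equation, an idea that goes back to Lewy [Le].

Constants may depend on the wave, but never on $n$ or on the Bloch exponent. Auxiliary notation is local to each proof.

## 2. The Hill operator of a wave

Along $\Gamma$ define
$$t=\int_0^x\frac{dx}q,\qquad b=\frac aq>0,\qquad s=\int_0^t\sqrt b\,dt,\qquad\Theta=\frac12\int_0^t(b+\omega)\,dt .$$
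Over one period, $t$ increases by $T$ and $s$ increases by $L$. A dot denotes $d/dt$.

Let $\mathcal L^0$ be $\mathcal L$ with $K$ replaced by $-i$. The substitution $(q\eta,\varphi)=e^{i\sigma t}(U,\Phi)$ turns the equation $\mathcal L^0(\eta,\varphi)=i\sigma(\eta,\varphi)$ into
$$\dot U=ibU-(\sigma+\omega)\Phi,\qquad\dot\Phi=bU+i\omega\Phi.\tag{2.1}$$
Eliminating $U$ gives
$$\frac d{dt}\Big(\frac{\dot\Phi-i\omega\Phi}b\Big)-i\dot\Phi+\sigma\Phi=0 .$$
With $\Phi=b^{1/4}e^{i\Theta}\psi$, this becomes Hill's equation
$$-\psi_{ss}+Q(s)\psi=\sigma\psi.\tag{2.2}$$
The potential $Q$ is analytic, $L$-periodic and independent of $\sigma$. It may be complex if $\omega\neq0$.

The functions $\Phi=e^{2i\Theta}$ and $\Phi=e^{i\omega t}$ are solutions for $\sigma=0$ and $\sigma=-\omega$, respectively. Hence (2.2) has the solutions
$$\psi_0=b^{-1/4}e^{i\Theta}\quad(\sigma=0),\qquad\psi_1=b^{-1/4}e^{i\omega t-i\Theta}\quad(\sigma=-\omega).\tag{2.3}$$

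Let $M(\sigma)$ be the monodromy matrix of (2.2), and let $\Delta=\frac12\operatorname{tr}M$. Write $\sigma=k^2$ and $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

**Lemma 3.** *The function $\Delta$ is real on $\mathbb R$, and $\Delta(k^2)=\cos kL+O(1/k)$ for bounded $\operatorname{Im}k$. For large $n$ it has a real critical point $\sigma_n=k_n^2$ with $k_n=n\pi/L+O(1/n)$, and*
$$(-1)^n\Delta(\sigma_n)=\cosh\gamma_n,\qquad0\le\gamma_n\le e^{-cn},\qquad\|M(\sigma_n)-(-1)^nI\|\le n^C\gamma_n .$$

This defines the numbers in Theorem 2.

*Proof.* For large $k$ put $\rho=\sqrt{\sigma(\sigma+\omega)}$, $d=\sigma+(b+\omega)/2$, and
$$y_1=\frac{e^{-i\Theta}U}{\sqrt{\sigma+\omega}},\qquad y_2=\frac{e^{-i\Theta}(U-i\Phi)}{\sqrt\sigma}.$$
By (2.1), $\dot y_1=i(dy_1-\rho y_2)$ and $\dot y_2=i(\rho y_1-dy_2)$. Thus $f_1=i(y_2-y_1)$ and $f_2=y_1+y_2$ satisfy
$$\dot f_1=(d-\rho)f_2,\qquad\dot f_2=-(d+\rho)f_1 .$$
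Here $d-\rho=b/2+O(1/\sigma)$. With $r=((d+\rho)/(d-\rho))^{1/4}$, the vector $(rf_1,f_2/r)$ solves the system with coefficient matrix
$$\sqrt{\sigma b+(b+\omega)^2/4}\;J+\frac{\dot r}r\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
The second term anticommutes with $J$ and is bounded in $C^1$. One integration by parts therefore shows that the monodromy of this system is $\widehat M=e^{kLJ}+O(1/k)$.

The matrix $\widehat M$ is real for real $k$. It is conjugate to $M$ by a matrix which, together with its inverse, is polynomially bounded in $k$. This proves the claims about $\Delta$. Cauchy's estimates give the critical points, the bounds $\Delta^{(j)}(\sigma)=O(k^{-j})$, and
$$(-1)^n\Delta''(\sigma)=-(1+o(1))\Big(\frac{L^2}{2\pi n}\Big)^2\qquad\text{for }\sigma-\sigma_n=o(n).\tag{2.4}$$

Write $\widehat M=\Delta I+x_0J+\left(\begin{smallmatrix}x_1&x_2\\x_2&-x_1\end{smallmatrix}\right)$. Since $\det\widehat M=1$,
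$$\Delta^2-1=x_1^2+x_2^2-x_0^2 .$$
Differentiating in $k$ at $k_n$ gives $x_0x_0'=x_1x_1'+x_2x_2'$. There $|x_0'|=L+o(1)$ and $x_1',x_2'=O(1/n)$, so $|x_0|\le C(|x_1|+|x_2|)/n$. Hence $\Delta^2-1\ge\frac12(x_0^2+x_1^2+x_2^2)$ at $k_n$. This gives $\gamma_n\geq0$, with $\gamma_n\to0$, and the bound on $M(\sigma_n)$.

By (2.4), the two solutions of $(-1)^n\Delta=1$ near $\sigma_n$ are at a distance comparable to $n\gamma_n$. This distance is the $n$th gap length of $Q$. The gap lengths of an analytic periodic potential, real or complex, decay exponentially [Pö, Theorem 1]. ∎

## 3. Proof of Theorem 2(a) and (b)

For $0\le r\le1$, let $\mathcal L^r$ be $\mathcal L$ with $K$ replaced by $K_r=-i+r(K+i)$. Let $\mathcal L^r_\mu$ be its realization on functions with $f(x+2\pi)=e^{2\pi i\mu}f(x)$. If $h=\infty$ and $\mu\in\mathbb Z$, we allow either one-sided limit of $K$ at frequency zero.

With $m=1/q$ and $W=q\eta$, the equation for the eigenvalue $i\sigma$ reads
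$$(\sigma m-D)W=DK_r\varphi,\qquad(\sigma m-D)\varphi=iam^2W-i\omega mK_r\varphi.\tag{3.1}$$
We have
$$\|(\sigma m-D)^{-1}\|\le\frac C{|\operatorname{Im}\sigma|},\qquad\|D(\sigma m-D)^{-1}\|\le\frac{C|\sigma|}{|\operatorname{Im}\sigma|}.$$
Solve the second equation for $\varphi$ and substitute in the first. A Neumann series then shows that $i\sigma$ is in the resolvent set when $|\operatorname{Im}\sigma|\ge C(1+|\sigma|^{1/2})$.

So $\mathcal L^r_\mu$ has compact resolvent. After conjugation by $e^{i\mu x}$, it depends continuously on $(r,\mu)\in[0,1]^2$ as a map $H^1\to L^2$. The Bloch decomposition gives $\operatorname{spec}\mathcal L=\bigcup_\mu\operatorname{spec}\mathcal L^1_\mu$.

For $\mu\notin\mathbb Z$ we have the Hamiltonian factorization
$$\mathcal L^1_\mu=\begin{pmatrix}0&1\\-1&\omega\partial_x^{-1}\end{pmatrix}\begin{pmatrix}a+\omega q&-q\partial_x\\\partial_x\circ q&\partial_xK\end{pmatrix}.$$
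The first factor is bounded, invertible and skew-adjoint, and the second is self-adjoint. Hence the spectrum of $-i\mathcal L^1_\mu$ is invariant under complex conjugation. By continuity, this holds for all $\mu$.

Define
$$\mathcal E(\sigma)=\Delta(\sigma)-\cos\big(T\sigma+\Theta(T)-2\pi\mu\big).$$
The monodromy $M^0$ of the differential equation $(\mathcal L^0-i\sigma)y=0$ is conjugate to $e^{i(T\sigma+\Theta(T))}M$. Therefore
$$\det(M^0-e^{2\pi i\mu})=-2e^{i(T\sigma+\Theta(T)+2\pi\mu)}\mathcal E(\sigma).\tag{3.2}$$
So the zeros of $\mathcal E$ are the eigenvalues of $-i\mathcal L^0_\mu$, and their orders are the algebraic multiplicities [Ga].

**Lemma 4.** *If $\sigma$ is an eigenvalue of $-i\mathcal L^r_\mu$ and $\varsigma=\operatorname{Re}\sigma$ is large, then $|\mathcal E(\sigma)|\le e^{-c\varsigma}$, uniformly in $r$ and $\mu$.*

*Proof.* We know that $|\operatorname{Im}\sigma|\le C\sqrt\varsigma$. Normalize the eigenfunction by $\|W\|+\|\varphi\|=1$. Put $m_0=\min m$ and $N=m_0\varsigma/4$. Let $\Pi$ project onto the frequencies $\xi\le N$, and let $A$ be the Fourier multiplier
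$$\exp\big(\delta\min\{(N-\xi)_+,N/2\}\big).$$
For multiplication by a periodic function $p$,
$$\|ApA^{-1}-p\|\le\sum_j|\hat p_j|(e^{\delta|j|}-1).$$
By analyticity, we can fix $\delta>0$ so that this is at most $m_0/4$ for $p=m$ and finite for $p=am^2$.

If $f=\Pi f$, then $\operatorname{Re}\langle A(\sigma m-D)A^{-1}f,f\rangle\ge N\|f\|^2$. It follows that
$$\varsigma\|f\|+\|Df\|\le C\|\Pi A(\sigma m-D)A^{-1}f\| .$$
Apply $\Pi A$ to (3.1), and put $W_1=\Pi AW$ and $\varphi_1=\Pi A\varphi$. Since $(1-\Pi)A=1-\Pi$, we obtain
$$\varsigma\|W_1\|\le C\|D\varphi_1\|+C\varsigma,\qquad\varsigma\|\varphi_1\|+\|D\varphi_1\|\le C(\|W_1\|+\|\varphi_1\|)+C\varsigma .$$
Thus $\|\varphi_1\|_{H^1}\le C\varsigma$. So the part of $\varphi$ with frequencies at most $N/2$ is $O(e^{-c\varsigma})$ in $H^1$. At the other frequencies, $(1+\xi)|1-\tanh h\xi|\le e^{-c\varsigma}$. Hence $\|(K+i)\varphi\|_{H^1}\le e^{-c\varsigma}$, and
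$$\|(\mathcal L^0-i\sigma)(\eta,\varphi)\|\le Ce^{-c\varsigma}.$$

The fundamental matrix of this differential system and its inverse are bounded by $e^{C\sqrt\varsigma}$ over a period. By variation of constants, the initial vector $y_0$ satisfies
$$|y_0|\ge e^{-C\sqrt\varsigma},\qquad|(M^0-e^{2\pi i\mu})y_0|\le e^{C\sqrt\varsigma-c\varsigma}.$$
Now use (3.2) and decrease $c$. ∎

**Pairing eigenvalues with zeros.** Let $\sigma$ be as in Lemma 4. Then $\Delta(\sigma)$ is bounded, so the cosine in $\mathcal E$ is bounded, and so is $\operatorname{Im}\sigma$. Consequently $\Delta(\sigma)$ is within $o(1)$ of $[-1,1]$, which forces $\operatorname{Im}\sigma=o(1)$.

On discs of fixed radius about large real points, $\mathcal E$ is $o(1)$-close to a member of the compact family
$$d-\cos(T\sigma+\chi),\qquad|d|\le1,\quad\chi\in\mathbb R/2\pi\mathbb Z .$$
By Hurwitz's theorem and compactness, $\mathcal E$ has at most two zeros in each such disc of radius $1/T$. For the same reason, $|\mathcal E(\sigma)|\ge c\min\{1,\operatorname{dist}(\sigma,\mathcal E^{-1}(0))\}^2$ there.

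By Lemma 4, the eigenvalues of $-i\mathcal L^r_\mu$ with real part comparable to $n^2$ therefore stay, for all $r$, in discs of radius $e^{-cn^2}$ about the zeros of $\mathcal E$. Each component of the union of these discs consists of at most two discs, and the rank of its Riesz projection is independent of $r$. So there is $c_0>0$ with the following property.

> (P) In this range, the eigenvalues of $-i\mathcal L^1_\mu$ and the zeros of $\mathcal E$ can be paired, with multiplicity, at distance at most $\delta_n=e^{-c_0n^2}$.

**Proof of (a).** Let $i\sigma\in\Sigma_n$ be an eigenvalue of $\mathcal L^1_\mu$. Then $i\bar\sigma$ is another. By (P), $\mathcal E$ has zeros $\sigma'$ and $\sigma''$ within $\delta_n$ of $\sigma$ and $\bar\sigma$, and it has no other zero nearby. Since $\mathcal E$ is real on $\mathbb R$, these two zeros are either conjugate, or real and at most $2\delta_n$ apart.

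As $\sigma'-\sigma''=o(1)$, any limiting function $d-\cos(T\sigma+\chi)$ has a double zero. Thus both $\Delta$ and the cosine equal $(-1)^n+o(1)$ at $\sigma$. In particular $\sigma-\sigma_n=o(n)$. For $\zeta-\sigma=o(1)$ we also have
$$(-1)^n\mathcal E(\zeta)=\big(\tfrac12T^2+o(1)\big)(\zeta-\sigma')(\zeta-\sigma'').$$
Let $\sigma_*$ be the nearby real critical point of $\mathcal E$. In both cases the factorization gives
$$(-1)^n\mathcal E(\sigma_*)\ge c|\sigma-\sigma_*|^2-C\delta_n^2 .$$

Put $\zeta_*=\sigma_*-\sigma_n$. Since $\mathcal E'(\sigma_*)=0$, (2.4) gives
$$|\sin(T\sigma_*+\Theta(T)-2\pi\mu)|\le C|\zeta_*|/n^2.\tag{3.3}$$
Using (2.4) again,
$$(-1)^n\mathcal E(\sigma_*)\le\cosh\gamma_n-1-c\zeta_*^2/n^2+C\zeta_*^2/n^4 .$$
The two bounds yield $|\sigma-\sigma_*|^2+\zeta_*^2/n^2\le C(\gamma_n^2+\delta_n^2)$, which proves (a).

**Proof of (b).** Suppose $\gamma=\gamma_n\ge\delta_n^{1/2}$. Parametrize $\mu$ by $\theta\in(-\pi,\pi]$, where
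$$T\sigma_n+\Theta(T)-2\pi\mu\equiv n\pi-\theta\pmod{2\pi}.$$
Put $\zeta=\sigma-\sigma_n$ and $\varepsilon=|\Delta''(\sigma_n)|^{1/2}\sim L^2/(2\pi n)$. By the proof of (a) and by (3.3), only $\zeta,\theta=O(n\gamma)$ can contribute to $\Sigma_n$. In that range,
$$2(-1)^n\mathcal E=\gamma^2-\varepsilon^2\zeta^2+(T\zeta-\theta)^2+O(n^3\gamma^3).$$
The error is $o(\gamma^2)$, because $\gamma\le e^{-cn}$. By Rouché's theorem and (P), there are exactly two nearby eigenvalues, at
$$\zeta_\pm=\frac{T\theta\pm i\sqrt{(T^2-\varepsilon^2)\gamma^2-\varepsilon^2\theta^2}}{T^2-\varepsilon^2}+o(\gamma).$$

Let $y=\varepsilon\theta/(T\gamma)$. If $|y|$ exceeds $1$ by a fixed amount, then $\zeta_+$ and $\zeta_-$ have different real parts, so both are real by the conjugation symmetry. Uniformly for bounded $y$,
$$\frac{\varepsilon\operatorname{Re}\zeta_\pm}\gamma=y+o(1),\qquad\frac{T\operatorname{Im}\zeta_\pm}\gamma=\pm\sqrt{(1-y^2)_+}+o(1).$$
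This proves (b). ∎

The unstable Bloch exponents found here contain an interval, and hence contain rational numbers. So Theorem 1 also provides growing modes whose period is a multiple of $2\pi$.

## 4. Small gaps force meromorphic solutions

**Proposition 5.** *Let $Q$ be smooth, complex-valued and $\pi$-periodic. Suppose that for some $\alpha>1$ and some $k_n=n+O(1/n)$, the monodromy of (2.2) satisfies*
$$\|M(k_n^2)-(-1)^nI\|\le n^Ce^{-n^\alpha}\qquad\text{for all large }n .$$
*Let $y_1,y_2$ be the standard fundamental solutions at $s=0$. Then there is an entire function $\mathcal D(s)$ of finite order, with $\mathcal D(0)=1$, such that $\mathcal D(s)y_j(s,\sigma)$ extends to an entire function on $\mathbb C^2$. The extension has finite order in $s$, locally uniformly in $\sigma$.*

*Proof.* Fix a large integer $N$. Let $\mathbb D_0=\{|k|\le N+\frac12\}$, and let $\mathbb D_n=\{|k-n|\le\frac14\}$ for $|n|>N$. Below, $n$ ranges over these indices. Let $\mathcal O$ be the complement of the concentric discs whose radii are smaller by $\frac18$.

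*Step 1: Bloch solutions.* For $k\in\mathcal O$, the operator $(\partial_s+2ik)^{-1}$ has norm at most $4$ on the algebra of $\pi$-periodic functions with absolutely convergent Fourier series. It maps $Q$ to a function of norm $O(1/k)$. By contraction, the equation
$$p_s+2ikp+p^2=Q$$
has a periodic solution $p(s,k)=O(1/k)$, holomorphic in $k\in\mathcal O$.

Put $\chi_\pm=\exp\int_0^sp(\cdot,\pm k)$. Then $e^{\pm iks}\chi_\pm$ are Bloch solutions of (2.2). Introduce the row vectors $\chi=(\chi_+,\chi_-)$ and $F=(y_1,ky_2)$, and the matrix $\mathbf e=\operatorname{diag}(e^{iks},e^{-iks})$. For real $s$,
$$\chi\,\mathbf e=FV,\qquad V(k)=\begin{pmatrix}1&1\\i+p(0,k)/k&-i+p(0,-k)/k\end{pmatrix}.\tag{4.1}$$
The function $F$ is entire in $k$, and $V^{\pm1}$ are bounded on $\mathcal O$. For fixed real $s$ we have $\chi=\mathbf 1+O(1/k)$, where $\mathbf 1=(1,1)$.

*Step 2: $V$ almost extends into the discs.* Let $\widetilde M$ be the monodromy in the variables $(\psi,\psi_s/k)$. Then $\widetilde M=e^{\pi kJ}+O(1/k)$ near the real axis, and the columns of $V$ are eigenvectors of $\widetilde M$. Put $k_{-n}=-k_n$. For $n\ne0$, the matrix
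$$\frac{\widetilde M(k)-\widetilde M(k_n)}{k-k_n}$$
is holomorphic on $\mathbb D_n$. It equals $\beta_0(k)I+\beta_1(k)J+O(1/n)$, with $\beta_0,\beta_1$ bounded and $|\beta_1|\ge c$. So it has uniformly separated eigenvalues and holomorphic eigenvectors $(1,\pm i+O(1/n))^\top$. Let $V_n$ be the matrix of these eigenvectors.

On $\mathbb D_n\cap\mathcal O$, the displayed matrix differs from $(\widetilde M(k)-(-1)^nI)/(k-k_n)$ by $O(|n|^Ce^{-|n|^\alpha})$. After decreasing $\alpha>1$ slightly, we obtain
$$\|V-V_n\|+\|V^{-1}-V_n^{-1}\|\le Ce^{-2|n|^\alpha}\quad\text{on }\mathbb D_n\cap\mathcal O.\tag{4.2}$$
This also holds for $n=0$, with $V_0=I$.

*Step 3: a linear equation for $\chi$.* Let $\|\cdot\|_n$ be the norm of $L^2(\partial\mathbb D_n)$. For a function $f$ on $\partial\mathbb D_n$, let $\pi_nf$ be the part of its Laurent series with negative powers of $k-n$, regarded as a function outside $\mathbb D_n$. Put $\mathcal Cf=\sum_n\pi_nf$.

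Suppose that $f$ is holomorphic outside the discs with $L^2$ boundary values, that $\sum\|\pi_nf\|_n<\infty$, and that $f\to f_\infty$ uniformly on the circles $|k|=j+\frac12$. Then Liouville's theorem gives
$$f=f_\infty+\mathcal Cf.\tag{4.3}$$

Let $\mathcal H$ be the Hilbert space of row vectors $f=\sum\pi_nf$ with
$$\|f\|^2=\sum_ne^{2|n|^\alpha}\|\pi_nf\|_n^2<\infty .$$
For $f\in\mathbb C^2\oplus\mathcal H$ and $s\in\mathbb C$, define
$$\mathcal B(s)f=f\mathbf eV^{-1}-\mathcal C(f\mathbf eV^{-1}),\qquad\mathcal A(s)f=\mathcal C\big((\mathcal B(s)f)\,V\mathbf e^{-1}\big).$$
Convergence is checked in Step 4. By (4.3), $\mathcal B(0)$ vanishes on $\mathcal H$, and hence so does $\mathcal A(0)$.

For real $s$, (4.1)–(4.3) show that $\chi-\mathbf 1=\mathcal C\chi\in\mathcal H$. Since $F$ is entire, $\mathcal B(s)\chi=F$, and so $\mathcal A(s)\chi=\mathcal C\chi$. That is,
$$(I-\mathcal A(s))(\chi-\mathbf 1)=\mathcal A(s)\mathbf 1.\tag{4.4}$$

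*Step 4: estimates for complex $s$.* Write $\Lambda$ for any bound of the form $\exp(C(1+|s|)^{\alpha/(\alpha-1)})$. The function $(f-\pi_nf)\mathbf eV_n^{-1}$ is holomorphic in $\mathbb D_n$. So (4.2) gives
$$\|\pi_n(f\mathbf eV^{-1})\|_n\le\Lambda e^{|ns|-|n|^\alpha}\|f\|,$$
and therefore $\|\mathcal B(s)f\|_n\le\Lambda e^{|ns|}\|f\|$.

By construction, $\mathcal B(s)f$ extends holomorphically into each $\mathbb D_n$. Thus
$$\pi_n\mathcal A(s)f=\pi_n\big((\mathcal B(s)f)(V-V_n)\mathbf e^{-1}\big).$$
Compute the Laurent coefficients of the right side on a slightly smaller circle. For a fixed $\varrho<1$, the term in $(k-n)^{-j}$ has $\mathcal H$-norm at most
$$\Lambda\varrho^je^{2|ns|-|n|^\alpha}\|f\|\le\Lambda\varrho^je^{-|n|}\|f\| .$$
So $\mathcal A(s)$ is an entire family of trace-class operators. Its singular values satisfy $s_l\le\Lambda e^{-c\sqrt l}$, and $\|\mathcal A(s)\mathbf 1\|\le\Lambda$.

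Let $\mathcal D(s)=\det(I-\mathcal A(s)|_{\mathcal H})$, so that $\mathcal D(0)=1$. Both $\mathcal D$ and $\mathcal D\,(I-\mathcal A)^{-1}$ are entire and bounded by $\prod_l(1+s_l)$ [GK, Chapter V, §5]. This product is at most $\exp(C(1+\log\Lambda)^3)$.

By (4.4) and (4.1), $\mathcal DF$ extends to an entire function of $s$ of finite order. The extension is holomorphic in $k$ outside the discs, with locally uniform bounds. Cauchy's formula on the circles $|k|=j+\frac12$ gives the same conclusion for all $k$. ∎

## 5. Bernoulli's law in the complex domain

**For the rest of the paper, assume that the wave is not flat and that Theorem 2(c) fails.** We derive a contradiction.

By Lemma 3, Proposition 5 applies after rescaling $s$. So all solutions of (2.2) are meromorphic functions of $s\in\mathbb C$ of finite order. By (2.3), so are
$$\sqrt b=-i\,\partial_s\log(\psi_0/\psi_1),\qquad\tau:=e^{i\omega t}=\sqrt b\,\psi_0\psi_1,\qquad b^{1/4}e^{i\Theta}=\sqrt b\,\psi_0.\tag{5.1}$$
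Hence the same holds for solutions of (2.1) whose initial data are polynomial in $\sigma$, and for their $\sigma$-derivatives.

On $\Gamma$ put $u=\dot z$ and $v=\bar u$. A surface particle has velocity $-u$ and acceleration $\dot u$, and $-\nabla P=ibu$. So Euler's equation gives
$$\dot z=u,\qquad\dot u=ibu-ig,\qquad\dot v=-ibv+ig.\tag{5.2}$$
Bernoulli's law reads $R:=uv=B-2gY$, with $B$ constant. In particular, $R$ is not constant.

Put $\kappa=\omega/(2g)$ and
$$G=\kappa B-(\overline{\mathbf V}+\omega Y).$$
This function is holomorphic near $\overline\Omega$, bounded on $\Omega$, periodic, and real on the bed. On $\Gamma$ we have $G=v+\kappa R=v(1+\kappa u)$. Since $\dot R=ig(u-v)$, the function $R$ solves the case $\epsilon=1$ of
$$R\,\frac{dR}{dz}=\epsilon\,ig\big(R-(G-\kappa R)^2\big),\qquad\epsilon=\pm1.\tag{5.3}$$
Here $R$ is extended holomorphically to a neighbourhood of $\Gamma$.

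**Lemma 6.** *In infinite depth, $R$ has no single-valued meromorphic extension to the complement of a closed discrete set in $\Omega$.*

*Proof.* Suppose it has one. By (5.3), $|dR/dw|\le C|R|$ wherever $|R|\ge1$. So $\log^+|R|$ is uniformly Lipschitz in $w$. Hence $R$ is holomorphic and periodic in the lower half-plane, with at most exponential growth.

As a function of $e^{-iw}$ on the unit disc, $R$ therefore has at most a pole at the origin. A pole of order $m\geq1$ would give $R_z/R\to im$ at great depth. But (5.3) would then give $R_z/R\to-ig\kappa^2$, which is impossible since $g>0$. So $R$ is holomorphic in the disc and real on the circle. It is therefore constant, a contradiction. ∎

**Lemma 7.** *Suppose that $z$ and $u$ extend to meromorphic functions of $s\in\mathbb C$ of finite order, and that $G$ is not constant. Then the depth is finite. For some $\beta>0$, the function $z(s)$ maps $\{-\beta\le\operatorname{Im}s\le0\}$ conformally onto $\overline\Omega$, and, as functions of $s$,*
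$$z(\bar s-2i\beta)=\overline{z(s)},\qquad G(\bar s-2i\beta)=\overline{G(s)}.\tag{5.4}$$

*Proof.* The functions $v(s)=\overline{u(\bar s)}$, $R=uv$ and $G=v(1+\kappa u)$ are also meromorphic of finite order.

Let $S$ be the complete Riemann surface of the function $G(z)$, including its poles and algebraic branch points [We, §§2–3]. It carries meromorphic functions $Z$ and $\mathcal G$, and it contains a copy of $\overline\Omega$. The pair $(z(s),G(s))$ defines a nonconstant holomorphic map $H:\mathbb C\to S$ with $z=Z\circ H$ and $G=\mathcal G\circ H$.

Periodicity gives an automorphism $\theta$ of $S$ such that
$$Z\circ\theta=Z+2\pi,\qquad\mathcal G\circ\theta=\mathcal G,\qquad H(s+L)=\theta(H(s)).$$
If $\theta$ had a fixed point, the second identity would force it to have finite order, contradicting the first. In particular, $S$ is not the sphere. By Liouville's theorem, its universal cover is $\mathbb C$.

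Lift $H$ to an entire function $\widehat H$. A lift of $\theta$ has no fixed point, so it is a translation. Hence $\widehat H(s+L)=\widehat H(s)+\ell$ for some $\ell\ne0$, and the lift of $\mathcal G$ is $\ell$-periodic.

The function $\exp(2\pi i\widehat H/\ell)$ omits $0$ and $\infty$. All points where it equals $1$ lie in one level set of the finite-order function $G(s)$. By Nevanlinna's second main theorem [Ha], it has finite order. So $\widehat H$ is a polynomial, and it is affine because its derivative is periodic. Thus $H$ is a universal covering of $S$.

The inclusion $\overline\Omega\subset S$ therefore lifts to an injective holomorphic function $s(z)$. It extends the parameter $s$ on $\Gamma$ and satisfies $s(z+2\pi)=s(z)+L$. Then $R(s(z))$ is meromorphic in $\Omega$, so the depth is finite by Lemma 6.

Since $G$ is real on the bed, conjugating both $Z$ and $\mathcal G$ defines an antiholomorphic involution of $S$ that fixes the bed pointwise. It lifts to the reflection of $\mathbb C$ in a line containing the image of the bed. This line is invariant under translation by $L$, so it is horizontal. The conclusions follow. ∎

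### Proof of Theorem 2(c) for $\omega=0$

Take the solution of (2.1) with $U(0)=\sigma u(0)/(ig)$ and $\Phi(0)=1$. Put $H=U-i\Phi$, so that $\dot H=-\sigma\Phi$. Denote Taylor coefficients in $\sigma$ by subscripts. Then $U_0=0$, $\Phi_0=1$, and
$$\dot U_1=ibU_1-1,\qquad\dot H_1=-1,\qquad\dot H_2=i(U_1-H_1).$$
Comparison with (5.2) gives
$$u=igU_1,\qquad z=g\big(H_2-\tfrac i2H_1^2\big)+\text{const}.$$
So $u$ and $z$ are meromorphic of finite order. Also $G=v$ is not constant, because $R$ is not. Lemma 7 applies.

Call $s\in\mathbb C$ *good* if $z_s$ and $G$ are both finite and nonzero at $s$. All points of the strip in Lemma 7 are good, because $Gz'(w)$ is a nonzero constant. By (5.4), the good set is invariant under reflection in the line $\operatorname{Im}s=-\beta$.

It is also invariant under reflection in the real axis. At a good point, $z$ is a local coordinate, and $R$ is a meromorphic solution of $RR_z=ig(R-G^2)$. Comparing orders shows that $R$ has neither a zero nor a pole there. Therefore
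$$\overline{G(\bar s)}=u(s)=R/G\qquad\text{and}\qquad\overline{z_s(\bar s)}=z_s\,v/u$$
are finite and nonzero.

These two reflections carry the strip over the whole plane, so every point is good. Thus $G(s)$ is entire, zero-free, periodic and of finite order. This forces $G=Ce^{2\pi ijs/L}$ with $j\in\mathbb Z$. Since $G$ is real on a horizontal line, $j=0$. This contradiction completes the irrotational case. ∎

## 6. Proof of Theorem 2(c) for $\omega\ne0$

The function $\tau=e^{i\omega t}$ in (5.1) is meromorphic of finite order. It satisfies $\tau(s)\overline{\tau(\bar s)}=1$, and
$$f:=\tau_s/\tau=i\omega/\sqrt b$$
is $L$-periodic.

### 6.1 The case in which $\tau$ has no poles

In this case $\tau$ has no zeros either. So $f$ is a periodic polynomial, and $b$ is constant. By (5.2),
$$u=\frac gb+Ae^{ibt},\qquad z=\frac{gt}b+\frac A{ib}e^{ibt}+\text{const},\qquad t=\frac s{\sqrt b},$$
where $A\ne0$ because the wave is not flat. The coefficient of $e^{ibt}$ in $G=v(1+\kappa u)$ is $\kappa Ag/b\ne0$, so Lemma 7 applies. But the identity $z(s-2i\beta)=\overline{z(\bar s)}$ is impossible, since only its left side contains $e^{ibt}$.

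We may therefore assume that $\tau$ has a pole. Now $u$ and $z$ may be multivalued in $s$, and Lemma 7 is unavailable. Instead we construct a second solution of (5.3) and follow it towards the pole.

### 6.2 A second solution

We use the following case of Painlevé's continuation principle.

**Lemma 8.** *Let $z$ and $G$ be holomorphic on a Riemann surface, with $dz$ and $G$ nowhere zero. Any local solution of (5.3) extends continuously along any piecewise regular analytic path. It is holomorphic except at a locally finite set of points of the path, where $R=0$ and the solution has a square-root branch point.*

*Proof.* On compact parts of the path, $|dR|\le C|R||dz|$ when $|R|\ge1$. So $R$ is bounded, and then $R^2$ is Lipschitz by (5.3). Hence $R$ has a limit at the end of any interval of existence.

If the limit is nonzero, the equation is regular there. If it is zero, (5.3) is a regular equation for $z$ as a function of $R$. It has a holomorphic local first integral, which is constant along the solution. So the solution lies on a curve $z-z_0=CR^2+\cdots$ with $C\ne0$, and can be continued on that curve. ∎

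Small detours turn such an extension into an ordinary analytic continuation that avoids any given discrete set. We make such detours without further comment. Note that $G\not\equiv0$, since $u$ is not constant.

We now choose two holomorphic germs $R_1,R_2$ at a point $z_0\in\overline\Omega$.

* In infinite depth, Lemmas 6 and 8 give two *distinct* analytic continuations $R_1,R_2$ of $R$ to the same point $z_0\in\Omega$. Put $\epsilon=1$.
* In finite depth, continue $R$ to a germ $R_1$ at a point $z_0$ of the bed. Put $R_2(z)=\overline{R_1(\bar z)}$ and $\epsilon=-1$.

In both cases $R_2$ solves (5.3) with this $\epsilon$. Define $v_2=G-\kappa R_2$, $u_2=R_2/v_2$ and $dt_2=dz/u_2$. For a suitable constant in $t_2$, there are germs $b_2$ and $s_2$ such that
$$\frac{du_2}{dt_2}=\epsilon(ib_2u_2-ig),\quad\frac{dv_2}{dt_2}=\epsilon(ig-ib_2v_2),\quad\Big(\frac{ds_2}{dt_2}\Big)^2=b_2,\quad e^{i\omega t_2}=\tau(s_2).\tag{6.1}$$
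For $\epsilon=1$, these are analytic continuations of identities that hold on $\Gamma$. For $\epsilon=-1$, they are the reflections of the corresponding identities for $R_1$, using $\tau(s)\overline{\tau(\bar s)}=1$. They persist under further continuation that avoids the zeros and poles of $u_2,v_2,b_2$.

Let $\mathcal X$ be the universal cover of the $s$-plane with the zeros and poles of $f$ removed. By the linear equations (5.2), the functions $t,z,u,v,R,G$ are holomorphic on $\mathcal X$. Continuing $s$ along the path that defines $R_1$ identifies a neighbourhood of a generic such $z_0$ with an open subset of $\mathcal X$, on which $R=R_1$. So $R_2$ is a local solution of (5.3) on $\mathcal X$. By Lemma 8, it can be continued along paths in $\mathcal X\setminus\{uG=0\}$.

### 6.3 The first solution near a pole of $\tau$

Put $\xi=ig\kappa t$, and rescale by replacing
$$(z,u,v,G,R,b)\quad\text{with}\quad\big(ig\kappa^2z,\ \kappa u,\ \kappa v,\ \kappa G,\ \kappa^2R,\ b/(g\kappa)\big).$$
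Do the same for the second solution, with $\xi_2=ig\kappa t_2$. We allow translations of $\xi$ and $\xi_2$. With primes denoting $d/d\xi$,
$$z'=u,\quad u'=bu-1,\quad v'=1-bv,\quad G=v(1+u),\quad b=-g\kappa(s')^2,\quad\tau=Ce^{2\xi}.\tag{6.2}$$

At a pole of $\tau$ of order $m$, the function $e^{-2\xi/m}$ is a local coordinate in the $s$-plane. So a half-plane $\operatorname{Re}\xi>N$ maps holomorphically into $\mathcal X$.

Write $E$ for any quantity that is $O(e^{-c|\xi|})$ on the ray or closed subsector of $|\arg\xi|<\pi/2$ under consideration. Then
$$b=\beta_1e^{-\nu\xi}(1+E),\qquad\nu=4/m>0,\quad\beta_1\ne0 .$$
Integrating (6.2) and translating $\xi$, we find a constant $p_1$ such that
$$u=-\xi+E,\quad v=\xi+p_1+E,\quad z=-\tfrac12\xi^2+\text{const}+E,\quad G=(\xi+p_1)(1-\xi)+E.\tag{6.3}$$

### 6.4 The second solution near the pole

Choose $\vartheta=\pi/3$ if $\epsilon=1$, and $\vartheta=\pi/6$ if $\epsilon=-1$. In both cases $\epsilon\cos2\vartheta=-\frac12$. Continue $R_2$ in $\mathcal X$ to a distant point of the ray $\xi=re^{i\vartheta}$, and then along this ray.

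For $v_2=G-R_2$, equation (5.3) becomes
$$v_2'=G'-\epsilon u+\epsilon u\,\frac{v_2^2}{G-v_2}.\tag{6.4}$$
Put $y=v_2/\xi$. Uniformly for bounded $y$,
$$y'=\epsilon y^2+\epsilon-2+O(1/\xi),\tag{6.5}$$
where the error is holomorphic in $(\xi,y)$.

**Lemma 9.** *There is $y_*$ with $\epsilon y_*^2=2-\epsilon$ such that $v_2$ is holomorphic in the distant part of a sector around the ray, and $v_2=y_*\xi+O(1)$ there. If $\epsilon=1$, then $y_*=-1$.*

*Proof.* *Step 1: $y$ does not tend to infinity along the ray.* Suppose it does. Then $\rho=G/v_2$ is nonzero and $o(r)$. By (6.4),
$$(\rho-\log\rho)'=(\rho-1)\frac{G'}G-\epsilon u-(G'-\epsilon u)\frac{G-v_2}{v_2^2}=\epsilon\xi+o(r).$$
Hence $\operatorname{Re}\rho-\log|\rho|=-r^2/4+o(r^2)$. This contradicts $\operatorname{Re}\rho-\log|\rho|\ge-2|\rho|$.

*Step 2: $y$ converges.* Let $\pm y_0$ be the roots of $\epsilon y^2=2-\epsilon$. They are $\pm1$ or $\pm i\sqrt3$, so we may label them so that $\operatorname{Re}(\epsilon y_0e^{i\vartheta})<0$. Put
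$$\ell=\log\Big|\frac{y-y_0}{y+y_0}\Big| .$$
By (6.5), $d\ell/dr=\operatorname{Re}(2\epsilon y_0e^{i\vartheta})+o(1)$, uniformly for $y$ in compact subsets of $\mathbb C\setminus\{\pm y_0\}$.

Each finite nonzero level set of $\ell$ is such a compact set. For large $r$ it can therefore be crossed only downwards. So $\ell$ has a limit in $[-\infty,\infty]$.

Suppose this limit is finite. By Step 1 and (6.5), $y$ then spends infinitely many disjoint intervals of a fixed length in one compact subset of $\mathbb C\setminus\{\pm y_0\}$. On each of them $\ell$ drops by a fixed amount, which contradicts convergence. Hence $y\to y_*\in\{\pm y_0\}$.

*Step 3: extension to a sector.* Put $d=y-y_*$ and $\Lambda=2\epsilon y_*$. Then $d'=\Lambda d+\mathcal N(\xi,d)$, where
$$\mathcal N=O(|d|^2+|\xi|^{-1}),\qquad\partial_d\mathcal N=O(|d|+|\xi|^{-1}).$$

If $\operatorname{Re}(\Lambda e^{i\vartheta})<0$, integrate from a distant point of the ray in all directions close to $\vartheta$. This gives a holomorphic extension with $d=O(1/\xi)$.

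If $\operatorname{Re}(\Lambda e^{i\vartheta})>0$, every solution tending to zero along the ray satisfies
$$d(\xi)=-\int_\xi^{\xi+e^{i\vartheta}\infty}e^{\Lambda(\xi-\zeta)}\mathcal N(\zeta,d(\zeta))\,d\zeta .$$
The right side is a contraction on small bounded functions on the distant part of the ray. It is also a contraction on holomorphic functions bounded by $C/|\xi|$ in the distant part of a thin sector. So the solution is unique and has the required extension.

Finally, suppose $\epsilon=1$ and $y_*=1$. The uniqueness just proved applies, and $v/\xi$ is also a solution tending to $1$. Thus $v_2=v$ and $R_2=R$. Continuing backwards gives $R_2=R_1$ at $z_0$, contrary to our choice. ∎

By Lemma 9 and Cauchy's estimates, in a thinner sector,
$$v_2'=y_*+O(1/\xi),\qquad u_2=\frac G{v_2}-1=-\frac\xi{y_*}+O(1),\qquad\xi_2'=\frac u{u_2}=y_*+O(1/\xi).$$
So $dv_2/d\xi_2=1+O(1/\xi)$. By (6.1), $dv_2/d\xi_2=\epsilon(1-b_2v_2)$. Therefore
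$$-g\kappa\Big(\frac{ds_2}{d\xi_2}\Big)^2=b_2=\frac{1-\epsilon+O(1/\xi)}{v_2},\qquad\tau(s_2)=Ce^{2\xi_2}.\tag{6.6}$$

### 6.5 Finite depth

Here $\epsilon=-1$, so $b_2\sim2/(y_*\xi)$. With $\zeta=\xi^{1/2}$, (6.6) shows that $ds_2/d\zeta$ tends to a nonzero constant. So $s_2$ is injective on the distant part of a sector, and its image contains the distant part of a sector of the $s$-plane. There,
$$f(s_2)=2\,\frac{d\xi_2}{ds_2}=C_1s_2(1+o(1)),\qquad C_1\ne0 .$$
By Cauchy's estimate, $f_s\to C_1$ in a thinner sector. Hence $f(s+L)-f(s)\to C_1L\neq0$ along a ray. This contradicts the periodicity of $f$.

### 6.6 Infinite depth

Here $\epsilon=1$, $y_*=-1$ and $b_2=O(\xi^{-2})$. We work on a ray of the sector that avoids the zeros of $b_2$. On it, $\xi_2=-\xi+O(\log r)$, and (6.6) gives
$$|s_2|\le C\log r,\qquad|\tau(s_2)|\le e^{-cr}.$$

Since $\tau$ has finite order, the minimum modulus theorem gives an exponent $N$ and radii $\varrho_j\to\infty$ such that $|\tau|\ge\exp(-\varrho_j^N)$ on $|s|=\varrho_j$. If $s_2$ were unbounded, it would cross these circles at parameters $r_j\to\infty$ with $cr_j\le(C\log r_j)^N$. This is impossible.

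So $s_2$ is bounded. Its limit set is connected and consists of zeros of $\tau$, so $s_2$ converges to a zero of $\tau$. As in §6.3, it follows that
$$b_2=\beta_2e^{-\nu_2\xi_2}(1+E),\qquad\nu_2<0,\quad\beta_2\ne0 .$$
After a translation of $\xi_2$, the formulas (6.3) hold for $u_2,v_2,z,G$, with $\xi_2$ and a constant $p_2$ in place of $\xi$ and $p_1$.

The two formulas for $z$ give $\xi_2^2=\xi^2+k+E$ for a constant $k$. Thus $\xi_2=-\xi-k/(2\xi)+O(\xi^{-3})$. Comparing the coefficients of $\xi$, $1$ and $\xi^{-1}$ in the two formulas for $G$ gives
$$p_1+p_2=2,\qquad k=p_2-p_1,\qquad(1-p_2)k=0 .$$
Hence $p_1=p_2=1$, $k=0$ and $\xi_2=-\xi+E$.

It remains to compare the leading exponentially small terms. Put $\delta=u+v-1$. By (6.2),
$$\frac{dG}{dz}-2=-\frac{\delta+bv}u,\qquad\delta'=b(u-v)=-b(2\xi+1+E).$$
Since $\delta\to0$, integration gives
$$\delta=\beta_1e^{-\nu\xi}\Big(\frac{2\xi+1}\nu+\frac2{\nu^2}+E\Big).$$
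Therefore
$$\xi\Big(\frac{dG}{dz}-2\Big)=\beta_1e^{-\nu\xi}\big(P_\nu(\xi)+E\big),\qquad P_\nu(\xi)=\Big(1+\frac2\nu\Big)\xi+1+\frac1\nu+\frac2{\nu^2}.$$
The polynomial $P_\nu$ is nonzero for every real $\nu\neq0$, since its constant term is positive.

The same formula holds with $(\xi_2,\beta_2,\nu_2)$ in place of $(\xi,\beta_1,\nu)$, and $dG/dz$ is the same function in both. Since $\xi_2=-\xi+E$, it follows that $\nu_2=-\nu$, and that $P_\nu(\xi)$ and $P_{-\nu}(-\xi)$ are proportional. But with $x=1/\nu$, the determinant of their coefficients is
$$(1+2x)(1-x+2x^2)-(2x-1)(1+x+2x^2)=2 .$$
This contradiction completes the proof of Theorem 2(c), and hence of Theorem 1. ∎
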